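\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\bt}{\mathbf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}

\begin{document}

\title[The BCOV formula in toric and quiver flag varieties]{The BCOV formula in all genera for Calabi--Yau threefolds in toric and quiver flag varieties}
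\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Feynman formula of Bershadsky, Cecotti, Ooguri and Vafa, in every genus, for all Batyrev--Borisov Calabi--Yau threefolds and for Calabi--Yau zero loci in quiver flag varieties. The holomorphic ambiguity is a rational function of degree $O(g)$. In the toric case its poles lie on the discriminant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bershadsky, Cecotti, Ooguri and Vafa (BCOV) \cite{BCOV} predicted the shape of the genus $g$ Gromov--Witten potential $F_g$ of a Calabi--Yau threefold. It should be a sum over graphs, built from periods of the mirror and from potentials of lower genus, plus a rational term called the holomorphic ambiguity. For the quintic, Zinger \cite{Zi} settled genus one, and Guo, Janda and Ruan \cite{GJR1} obtained the closed formula in genus two. The formula in all genera, up to finitely many constants in each, is due to Chang--Guo--Li \cite{CGL1,CGL2} and Guo--Janda--Ruan \cite{GJR2}. Lei \cite{Lei} extended it to three more Fermat hypersurfaces. For the quintic, the conifold gap \cite{CGYZ} and the Castelnuovo bound \cite{LR} now fix the constants for $g\le53$, and a conditional computation reaches $g=83$ \cite{He}.

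These four threefolds have Picard rank one, whereas the prediction concerns any number of parameters. For toric complete intersections, a proof by mixed-spin-$P$ fields is described in \cite{CGYZ} as work in progress. We prove the formula, by another method, for the following class. Throughout, a Calabi--Yau threefold is smooth, connected and projective, with $K_X=0$ and $b_1(X)=0$.

\begin{definition}\label{def:model}
A \emph{linear model} consists of a reductive group $G$ and representations $A,B,E$ with $\det A=\det E$, subject to the following conditions. Put $\theta=\det B$.
\begin{itemize}
\item[(L1)] A central one-parameter subgroup acts on $A\oplus B$ with positive weights.
\item[(L2)] For each $N\ge0$, all $\theta$-semistable points of $A\oplus B^N$ are stable. We write $V_N$ for the quotient stack, and $V=V_0$.
\item[(L3)] The equivariant polynomial maps $A\oplus B^N\to E$ generate the associated bundle $E$ on $V_N\setminus V$.
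\end{itemize}
A threefold $X$ \emph{has a linear model} if it is cut out transversally in $V$ by an equivariant polynomial map $s\colon A\to E$, and its points have trivial stabilizers.
\end{definition}

This class contains all Batyrev--Borisov threefolds \cite{Ba,BB}, and so the hypersurfaces attached to all $473{,}800{,}776$ reflexive polytopes of dimension four \cite{KS}. It also contains the zero loci of polynomial tautological bundles in quiver flag varieties. The ambient space need not be Fano or a manifold, and the bundle need not split.

We now describe the formula. Choose a basis $H_1,\dots,H_r$ of the rational characters of $G$, sufficiently divisible and close to the ray of $\theta$. Put
\[
q^\beta=\prod_i q_i^{H_i\cdot\beta},\qquad \partial_i=q_i\frac{\partial}{\partial q_i},\qquad \K=\C(q).
\]
Suppose given power series $I_0=1+O(q)$ and $I_1=O(q)$, the second with values in $H^2(X)$. The mirror map is $\tau=\sum_iH_i\log q_i+I_1/I_0$. We include the classical terms in $F_0$ and $F_1$, and set, for $x\in H^2(X)$ and $y\in\C$,
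\begin{equation}\label{eq:Psi}
\Psi(x,y)=(1-y)^{1-\chi(X)/24}\exp\sum_{2g-2+n>0}\frac{\hbar^{g-1}I_0^{2-2g}}{(1-y)^{2g-2+n}}\,\frac{\partial_x^nF_g(\tau)}{n!}.
\end{equation}

We use complex degrees on cohomology and give $z$ and $w$ degree one. Let $\eta(a,b)=I_0^2\int_Xab$. A \emph{splitting} is an endomorphism $P(z)=1+P_1z+P_2z^2+P_3z^3$ of $H^*(X)[z]$ of degree zero with $P^*(-z)P(z)=1$. Its coefficients may lie in the fraction field of $\C[[q]]$. It defines a linear form $\ell$ on $H^2(X)$ by $Px=x+z\ell(x)\one$. Its \emph{propagator} $\Delta$ is the part of bidegree $(1,1)$ of
\begin{equation}\label{eq:edge}
\frac{\eta^{-1}-(P(z)\otimes P(w))\,\eta^{-1}}{z+w}.
\end{equation}
Reading $z\one$ and $w\one$ as $\partial_y$, we regard $\Delta$ as a second order operator in $(x,y)$. The Feynman sum of BCOV is
\begin{equation}\label{eq:f}
\sum_g\hbar^{g-1}f_g(x,y):=\log\big(e^{\hbar\Delta/2}\Psi\big)\big(x,y+\ell(x)\big),\qquad f_g:=f_g(0,0).
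\end{equation}
Write $\log\Psi=\sum\hbar^{g-1}\sF_g$, and denote derivatives at $(x,y)=0$ by subscripts. In genus two, \eqref{eq:f} reads
\begin{equation}\label{eq:g2}
\begin{aligned}
I_0^{-2}F_2=f_2&-\tfrac12\Delta^{ab}(\sF_{1,ab}+\sF_{1,a}\sF_{1,b})
-\Delta^{ab}\Delta^{cd}\big(\tfrac12\sF_{1,a}\sF_{0,bcd}+\tfrac18\sF_{0,abcd}\big)\\
&-\Delta^{ab}\Delta^{cd}\Delta^{mn}\big(\tfrac18\sF_{0,abc}\sF_{0,dmn}+\tfrac1{12}\sF_{0,acm}\sF_{0,bdn}\big).
\end{aligned}
\end{equation}
For the quintic, the theorem of \cite{GJR1} is equivalent to \eqref{eq:g2} with an explicit rational function $f_2$; see \cite{CGL2}.

The propagators are singled out by genus zero data. Let
\[
\nabla_i=z\partial_i+z\,\partial_i\log I_0-(\partial_i\tau)*_\tau .
\]
Let $\cD$ be the $\K[z]$-span of all $\nabla_{i_1}\cdots\nabla_{i_n}\one$, and let $\cD_0$ be the space of values of its elements at $z=0$. We call $P$ \emph{adapted} if $P\cD_0\subset\cD$.

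By the \emph{toric case} we mean that $V$ is the canonical stack of a simplicial projective toric variety, with toric divisors $D_\rho$, and that $E$ is a sum of nef line bundles $L_j$ on this variety. Put
\[
\mathbb L=\operatorname{Hom}(\operatorname{Pic}V,\Z),\qquad
[D]_d=\frac{\prod_{a\le d}(D+az)}{\prod_{a\le0}(D+az)}\quad(a\in d+\Z).
\]
The $I$-function of $X$ is
\begin{equation}\label{eq:I}
I(q,z)=z\sum_{\beta\in\mathbb L\text{ effective}}q^\beta\,\frac{\prod_j[L_j]_{L_j\cdot\beta}}{\prod_\rho[D_\rho]_{D_\rho\cdot\beta}}=zI_0+I_1+O(z^{-1}).
\end{equation}
By the genus zero mirror theorem, $\cD$ is then the Picard--Fuchs module generated by $I$. The \emph{discriminant} is the set of $q\in(\C^*)^r$ for which the equations
\begin{equation}\label{eq:disc}
\prod_\rho D_\rho(p)^{(D_\rho\cdot\beta)_+}\prod_jL_j(p)^{(L_j\cdot\beta)_-}
=q^\beta\prod_\rho D_\rho(p)^{(D_\rho\cdot\beta)_-}\prod_jL_j(p)^{(L_j\cdot\beta)_+},
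\end{equation}
for all $\beta\in\mathbb L$, have a solution $p\ne0$ in $\mathbb L\otimes\C$. Here $a_\pm=\max(\pm a,0)$. This is the zero set of the principal determinant of \cite{GKZ}.

\begin{conjecture}[\cite{BCOV}]\label{conj}
Let $I_0$, $\tau$ and $\Delta$ be the fundamental period, the mirror map and a suitable propagator of the mirror family. Then each $f_g$ with $g\ge2$ is a rational function with poles on the discriminant, and is fixed by finitely many initial conditions.
\end{conjecture}

Our Main Theorem is as follows.

\begin{theorem}\label{main}
Let $X$ be a Calabi--Yau threefold with a linear model. There are series $I_0,I_1$, a splitting $P$ over $\C[[q]]$, a Zariski open set $0\in U\subset\C^r$, a polynomial $\delta$ with $\delta(0)\neq0$, and an integer $C$, with the following properties.
\begin{enumerate}
\item For every $g\ge2$, the series $f_g$ is a regular function on $U$, and $\delta^{Cg}f_g$ is a polynomial of degree at most $C(1+\deg\delta)g$.
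\item In the toric case, $I_0$ and $I_1$ are given by \eqref{eq:I}, and $U$ contains the complement of the discriminant in $(\C^*)^r$.
\item If the $H_i$ span $H^2(X,\Q)$, then $P$ is adapted, and every adapted splitting gives rational functions $f_g$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $h=h^{1,1}(X)$ and $g\ge2$.
\begin{enumerate}
\item $F_g(\tau(q))$ is determined by the data in Theorem~\ref{main}, the invariants of lower genus, and the invariants $N_{g,\beta}$ with $\sum_iH_i\cdot\beta\le C(1+\deg\delta)g$.
\item In a suitable frame, the $\binom{h+2}2+h$ entries of $\Delta$ and $\ell$ generate a $\K$-algebra which is closed under the $\partial_i$ and contains every $I_0^{2-2g}F_g$.
\item As polynomials in these generators, the potentials satisfy the holomorphic anomaly equation
\[
d_\Delta\sF_g=-\frac12\Big(\sF_{g-1,ab}+\sum_{0<j<g}\sF_{j,a}\sF_{g-j,b}\Big)\,d\Delta^{ab}.
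\]
\item The series $F_g(\tau(q))$ converge on a polydisc independent of $g$.
\end{enumerate}
\end{corollary}

Part (2) is the finite generation predicted in \cite{YY,AL}.

\begin{example}
For the elliptic threefold over $\mathbb P^2$, the ambient space is an orbifold which is not Fano. The $D_\rho$ are $2p_1$, $3p_1$, $p_1-3p_2$, $p_2$, $p_2$, $p_2$, and $L=6p_1$. In the coordinates dual to $p_1,p_2$, every $f_g$ is a polynomial in $q_1$, $q_2$ and the inverses of
\[
1+27q_2\qquad\text{and}\qquad(1-432q_1)^3-27\cdot432^3q_1^3q_2 .
\]
\end{example}

\begin{remark}
We do not reach Conjecture~\ref{conj} for arbitrary Calabi--Yau threefolds. We do not evaluate the finitely many constants in $f_g$, and $C$ is not optimal; for the quintic the results quoted above are sharper. If the $H_i$ do not span $H^2(X)$, we describe the potentials, and their derivatives in all K\"ahler directions, only along the image of $\tau$.
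\end{remark}

The proof realizes $X$ as a fixed component of a torus action on an orbifold $Y$ with $c_1(Y)>0$. This orbifold is the total space of the family of all extensions of $s$ from $V$ to $V_N$. Its invariants are polynomials in $q$ for dimension reasons. The other fixed components may be complicated, but we never compute their invariants: the summand belonging to $X$ is split off by a projector with rational coefficients. No $p$-fields are needed.

Several ideas are borrowed. Adding $N$ coordinates whose weights are roots of unity, and factoring the resulting $R$-matrix, come from \cite{CGL1,CGL2}. Proposition~\ref{prop:feyn} is the several-variable form of \cite[Theorem~3]{CGL2}. The resummation in Section~\ref{sec:loc} follows Givental \cite{Gi}. Torus actions on total spaces of families were used by Fan--Lee \cite{FL} and Gu\'er\'e \cite{Gu}.

Section~\ref{sec:master} constructs $Y$ and gives its localization formula. Section~\ref{sec:main} states three key propositions and deduces the Main Theorem. Section~\ref{sec:str} studies the $R$-matrix, and Section~\ref{sec:key} proves the key propositions.

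\section{A localization formula}\label{sec:master}

\subsection{Examples of linear models}

In the toric case take the Cox presentation $A=\bigoplus_\rho D_\rho$. Choose an ample divisor $\sum b_\rho D_\rho$ with $b_\rho\ge0$, and put $B=\bigoplus_\rho D_\rho^{\oplus b_\rho}$. A complete intersection curve class is positive on all $D_\rho$, which gives (L1). Semistability and stability depend only on the set of weights of the nonzero coordinates, which gives (L2). A nef line bundle is generated by monomials, and in a monomial we may replace a coordinate by another of the same weight. This gives (L3). Batyrev--Borisov threefolds are smooth and miss the singular locus of the ambient variety \cite{Ba,BB}, so they have linear models.

Next let $V$ be a quiver flag variety \cite{Cr}, with $G=\prod_iGL(W_i)$. Take $B=\bigoplus_iW_i$, and let $E$ be a polynomial representation with $\det E=\det A$. The quiver is acyclic, which gives (L1). The space $V_N$ is the quiver flag variety obtained by adding $N$ arrows from the source to each other vertex. Its tautological bundles are generated by paths from the source. Thus (L2) and (L3) hold.

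\subsection{The master space}

The group $GL_N$ acts on $V_N$ and moves any point into $V_{\dim B}$. Hence the orders of the stabilizers are bounded independently of $N$, and the characters near $\theta$ define the same stability for all $N$. After replacing $B$ by a sum of copies of itself, we may assume that $\theta$ and the $H_i$ come from ample line bundles on the coarse space of $V_N$. This space is projective by (L1). Condition (L1) also bounds the degrees of the equivariant maps $A\oplus B^N\to E$ independently of $N$.

Fix a prime $N\ge7$ which exceeds this bound and $\dim B$. Let $W$ be the space of equivariant polynomial maps $A\oplus B^N\to E$ that vanish on $A$. By deformation invariance we may take $s$ general. Define
\[
Y=\{(\xi,v)\in V_N\times W:\ s(\xi)+v(\xi)=0\}.
\]
The torus $T=\{\lambda\in(\C^*)^N:\prod\lambda_\alpha=1\}$ acts on the $\alpha$-th copy of $B$ with weight $t_\alpha$. Let $\sigma$ permute the copies cyclically. Both act on $W$, and so on $Y$.

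\begin{lemma}\label{lem:Y}
\begin{enumerate}
\item $Y$ is a smooth Deligne--Mumford stack, proper over $W$. We have $c_1(Y)=N\theta$ and $\dim Y\equiv3\pmod N$.
\item $Y^T$ is proper. It has $X$ as a component, with normal bundle $B^N\oplus W$.
\item On every other component of $Y^T$, the $T$-weight of $\theta$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ vary too. By (L3), the universal zero locus over $V_N\setminus V$ is a vector bundle. Generic smoothness shows that $Y$ is cut out transversally over $V_N\setminus V$ for general $s$. Over $V$ this follows from the transversality of $s$. Adjunction gives $c_1(Y)=N\theta$.

The weights of $W$ have the form $-\sum a_\alpha t_\alpha$ with $a_\alpha\ge0$ and $0<\sum a_\alpha<N$. They are nonzero on $T$, and $\sigma$ permutes them freely. So $N$ divides $\dim Y-3=N\dim B+\dim W$. Moreover $Y^T\subset V_N\times\{0\}$, and (2) follows.

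Let $\xi=(x,u_1,\dots,u_N)$ represent a fixed point outside $V$. The Lie algebra of $T$ acts at $\xi$ through a linear map to that of $G$. The nonzero $u_\alpha$ are joint eigenvectors with distinct characters $t_\alpha$. Since $N>\dim B$, some $u_\alpha$ vanishes. Choose a semi-invariant of weight $m\theta$, $m>0$, which vanishes on $A$ but not at $\xi$. We may take it homogeneous of degree $a_\alpha$ in each $u_\alpha$. Some but not all $a_\alpha$ are zero. The weight of $m\theta$ at $\xi$ is therefore $-\sum a_\alpha t_\alpha\ne0$.
\end{proof}

\subsection{Degrees}

Let $\zeta=e^{2\pi i/N}$, and specialize $t_\alpha=\zeta^\alpha$. Since $N$ is prime, no nonzero character of $T$ becomes zero. The equivariant orbifold cohomology of $Y$ therefore specializes to
\[
\sH=H^*_{\mathrm{orb}}(Y^T)=H^*(X)\oplus\sH'.
\]
Let $\pi_X$ be the projection to the first summand. Correlators of $Y$ are defined by virtual localization \cite{GP,Liu} and summed with weights $q^\beta$. Let $\Omega^Y_{g,n}$ be the corresponding classes on $\M_{g,n}$, and let $A_i$ be quantum multiplication by $H_i$.

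\begin{lemma}\label{lem:poly}
For $\gamma_j\in\sH$, the series $\int_{\M_{g,n}}\Omega^Y_{g,n}(\gamma_1,\dots,\gamma_n)\prod\psi_j^{k_j}$ is a polynomial in $q$ of degree $O(g+n)$. In particular $A_i$ is polynomial in $q$.
\end{lemma}

\begin{proof}
Take the $\gamma_j$ from a fixed basis of homogeneous equivariant classes. Before specializing, multiply the coefficient of $q^\beta$ by $e_T(W)$. The result is an equivariant integral over the fibre of $\M_{g,n}(Y,\beta)\to W$ at $0$. This fibre is proper, so the result is a polynomial in the $t_\alpha$. Its degree is
\[
\sum_j(\deg\gamma_j+k_j)+\dim W+(\dim Y-3)(g-1)-n-N\theta\cdot\beta .
\]
It vanishes if this number is negative. Finally $\sum k_j\le3g-3+n$, and $\theta$ is ample.
\end{proof}

Part of the grading survives the specialization. Normalize $\sigma$ by $\sigma^*t_\alpha=t_{\alpha-1}$. The map $\gamma\mapsto e^{2\pi i\deg\gamma/N}\sigma^*\gamma$ descends to an automorphism of $\sH$ of finite order. Its eigenspaces grade $\sH$ by $\Q/N\Z$. On $H^*(X)$ this is the usual grading, with degrees $0,1,\frac32,2,3$.

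A correlator is $\sigma$-equivariant and homogeneous in the $t_\alpha$. By Lemma~\ref{lem:Y}(1), its degree is $\sum(\deg\gamma_j+k_j)-n$ modulo $N$. Hence, for homogeneous $\gamma_j\in\sH$, it vanishes unless
\begin{equation}\label{eq:hom}
\sum_j(\deg\gamma_j+k_j)\equiv n\pmod N.
\end{equation}
The same argument applies to the \emph{twisted theory} of $Y^T$, whose virtual classes are divided by the Euler class of $R\pi_*f^*N_{Y^T/Y}$.

\subsection{Localization}\label{sec:loc}

In this subsection $\eta$ denotes the pairing on $\sH$, and $\phi_a,\phi^a$ are dual bases. Suppose $R(z)$ is a power series with $R^*(-z)R(z)=1$. For a system of classes $\Omega$, let $R.\Omega$ be the sum over stable graphs with $\Omega$ at the vertices, $R^{-1}(\psi)$ at the legs, and \eqref{eq:edge} for $P=R^{-1}$ at the edges. No translation is included. This is a left action \cite[Section~2]{PPZ}.

Put
\[
S(z)\gamma=\gamma+\sum_a\phi^a\Big\langle\phi_a,\frac\gamma{z-\psi}\Big\rangle^Y_{0,2},\qquad J(z)=zS^*(z)\one .
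\]
Each coefficient in $q$ is rational in $z$, and we expand it at $z=0$. Let $[\,\cdot\,]_+$ keep the nonnegative powers, and put
\[
\bt(z)=[J(-z)+z\one]_+ .
\]
Insert arbitrarily many copies of $\bt(\psi)$ into the twisted theory of $Y^T$, with the usual factorials. This defines correlators $\dl\cdots\dr^{\bt}$, classes $\Omega^\bt_{g,n}$ on $\M_{g,n}$, and an operator $S_\bt$. All of them respect the decomposition $H^*(X)\oplus\sH'$.

We use the following standard facts \cite{KM,CG,Ts}. Both $S$ and $S_\bt$ are symplectic, and
\begin{gather}
(z\partial_i-A_i)\,S=S\,(z\partial_i-H_i),\label{eq:qde}\\
\sum_{a,b}\phi^a\otimes\phi^b\Big\langle\frac{\phi_a}{-z-\psi},\frac{\phi_b}{-w-\psi}\Big\rangle^Y_{0,2}
=\frac{\eta^{-1}-(S(z)^{-1}\otimes S(w)^{-1})\eta^{-1}}{z+w},\label{eq:V}\\
u(z)+\sum_a\phi^a\Big\langle\!\Big\langle\frac{\phi_a}{-z-\psi},u(\psi)\Big\rangle\!\Big\rangle^{\bt}_{0,2}=S_\bt^{-1}[S_\bt u]_+\qquad(u\in\sH[[z]]).\label{eq:tangent}
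\end{gather}
Moreover, a descendant insertion $u(\psi)$ in $\Omega^\bt$ equals the ancestor insertion $[S_\bt u]_+$.

\begin{proposition}\label{prop:loc}
The operator $R=SS_\bt^{-1}$ is a power series in $z$ and $q$. It has degree $0$ modulo $N$, and $R=1$ at $q=0$. We have
\[
\Omega^Y=R.\Omega^\bt .
\]
\end{proposition}

\begin{proof}
A component of the domain of a $T$-fixed stable map is either mapped into $Y^T$ or rotated by $T$. A rotated component is rational and has at most two special points. So in the stable range the rotated components form chains. They are attached to \emph{vertices}, the maximal connected subcurves mapped into $Y^T$.

A node between a vertex and a chain has nonzero smoothing weight, so it persists along the fixed locus. The localization contribution splits at such a node, with factor $\eta^{-1}/(-\psi-\psi')$. Each vertex contributes the twisted theory. We need no description of the moduli of the chains, which may break.

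Stabilize the graph of vertices and chains. The surviving vertices form a stable graph. Its legs and edges come from genus zero trees, and further trees hang from its vertices as tails. At each point of attachment, such a tree begins with a rotated component.

Now localize a genus zero correlator of $Y$ with an insertion $\phi_a/(-z-\psi)$. If the marking lies on a vertex, then $\psi$ is nilpotent and only negative powers of $z$ occur. Otherwise $\psi$ is invertible. We then obtain a power series in $z$, which is the above node factor with $z=\psi'$. It follows that the tails sum to $\bt$. The legs with insertion $\gamma$ sum to $u=[S^{-1}\gamma]_+$. The edges sum to the part of \eqref{eq:V} with nonnegative powers of both $z$ and $w$.

The same localization shows that $S^{-1}\gamma$ is the left side of \eqref{eq:tangent}. Hence
\begin{equation}\label{eq:Rinv}
R^{-1}\gamma=\big[S_\bt[S^{-1}\gamma]_+\big]_+ .
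\end{equation}
Thus $R^{-1}$ is a power series, and it is the leg term after passing to ancestors. Since it is symplectic, $R$ is a power series too.

The operator $S_\bt$ contains no positive powers of $z$. So the edge term for ancestors is the nonnegative part of $S_\bt(z)\otimes S_\bt(w)$ applied to \eqref{eq:V}, that is, of
\[
\frac{(S_\bt(z)\otimes S_\bt(w))\eta^{-1}-\eta^{-1}}{z+w}+\frac{\eta^{-1}-(R(z)^{-1}\otimes R(w)^{-1})\eta^{-1}}{z+w}.
\]
The first fraction has only negative powers, and the second is a power series. This proves the formula. The assertion on the degree follows from \eqref{eq:hom}.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\subsection{The key propositions}

Let $\Omega_{g,n}$ be $I_0^{2-2g}$ times the Gromov--Witten class of $X$, in which $\beta$ is weighted by $e^{\tau\cdot\beta}$. This is a cohomological field theory (CohFT) with unit $\one$ and pairing $\eta=I_0^2\int_X$. A \emph{correlator} of a CohFT is the integral of one of its classes against a monomial in the $\psi$-classes.

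Given $\delta$, define the \emph{size} of $f\in\C[q,\delta^{-1}]$ as the least $m\ge0$ such that $\delta^mf$ is a polynomial of degree at most $m(1+\deg\delta)$. The size of a sum is at most the maximum of the sizes. Size is subadditive under products, and $\partial_i$ raises it by at most one.

\begin{proposition}\label{prop:rat}
There are $I_0,I_1,P,U,\delta$, and a graded vector bundle $\cH$ on $U$ whose completion at $0$ is identified with $H^*(X)[[q]]$, such that the following hold.
\begin{itemize}
\item[(a)] $\one$ is a global section of $\cH$, and $\eta$ is regular and nondegenerate on $\cH$.
\item[(b)] The operators $P^{-1}\nabla_iP$ preserve $\cH[z]$.
\item[(c)] The correlators of $P^{-1}.\Omega$ with $n\ge1$ are regular multilinear forms on $\cH$. The function $\int\psi_1(P^{-1}.\Omega)_{g,1}(\one)$ has size $O(g)$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:toric}
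In the toric case these data satisfy Theorem~\ref{main}(2).
\end{proposition}

\begin{proposition}\label{prop:feyn}
For every splitting $P$, the series \eqref{eq:f} equals
\[
\log(1-y)+\sum_{2g-2+n>0}\frac{\hbar^{g-1}}{n!}\int_{\M_{g,n}}(P^{-1}.\Omega)_{g,n}\big((x+y\psi\one)^{\otimes n}\big).
\]
\end{proposition}

\subsection{Proof of Theorem~\ref{main}}

Since $P\one=\one$, the CohFT $P^{-1}.\Omega$ has unit $\one$. Proposition~\ref{prop:feyn} and the dilaton equation give
\[
(2g-2)f_g=\int_{\M_{g,1}}\psi_1(P^{-1}.\Omega)_{g,1}(\one).
\]
So (1) follows from Proposition~\ref{prop:rat}. Part (2) is Proposition~\ref{prop:toric}.

For (3), let $\cH_\K$ be the space of rational sections of the even part of $\cH$. By (a) and (b), $\cD\subset P\cH_\K[z]$. By hard Lefschetz the $H_i$ generate $H^{\mathrm{even}}(X)$. Hence the quantum products of the $\partial_i\tau$ span it over $\C[[q]]$. Comparing dimensions gives $\cD_0=\cH_\K$, and induction on the degree gives $\cD=P\cH_\K[z]$. Thus $P$ is adapted.

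If $\widetilde P$ is adapted too, then $\widetilde P^{-1}P$ preserves $\cH_\K[z]$. It is the identity on $H^3(X)$. Therefore
\[
\widetilde P^{-1}.\Omega=(\widetilde P^{-1}P).(P^{-1}.\Omega)
\]
is a graph sum with rational vertex, leg and edge terms. Proposition~\ref{prop:feyn} completes the proof.\qed

\subsection{Proof of Corollary~\ref{cor}}

The polynomial $\delta^{Cg}f_g$ is determined by the Taylor coefficients of $f_g$ up to order $C(1+\deg\delta)g$. The difference $f_g-I_0^{2-2g}F_g$ involves only lower genera. This proves (1).

Choose a homogeneous frame of $\cH$ near $0$ which contains $\one$. In this frame all Taylor coefficients of all $f_g(x,y)$ are rational, and regular on a common neighbourhood of $0$. Inverting \eqref{eq:f} gives
\begin{equation}\label{eq:inverse}
\Psi=e^{-\hbar\Delta/2}\exp\sum_g\hbar^{g-1}f_g\big(x,y-\ell(x)\big).
\end{equation}
This writes each Taylor coefficient of $\sF_g$ as a polynomial in $\Delta$ and $\ell$ over $\K$. Differentiating these polynomials in $\Delta$ gives (3).

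The entries of $P$ generate the same algebra as $\Delta$ and $\ell$; see Section~\ref{sec:feyn}. In our frame write $\nabla_i=z\partial_i+z\Gamma_i-Q_i$. By (b),
\[
z\partial_iP+z\Gamma_iP-Q_iP=P\Theta_i(z)
\]
with $\Theta_i$ rational. The coefficient of $z^0$ shows that $Q_i$ is rational. That of $z^1$ shows that $\Gamma_i$ lies in the algebra. Hence so does $\partial_iP$, which proves (2).

Let $S_\tau$ be the $S$-operator of $X$ at $I_1/I_0$. Apply $I_0S_\tau^{-1}P$ to the frame and set $z=1$. The resulting matrix $Z\in GL(\C[[q]])$ satisfies $\partial_iZ=H_iZ+Z\Theta_i(1)$, where $\Theta_i$ is holomorphic at $0$. Sum over $i$. The usual majorant argument at a regular singular point then shows that $Z$ converges. Now $S_\tau^{-1}$ and $P$ are unipotent and block triangular in opposite directions, and the frame is block diagonal. The Gauss decomposition of $Z$ shows that $I_0$, $I_1$, $P$ and the frame converge. Part (4) follows from \eqref{eq:inverse}.\qed

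\subsection{Comparison with the propagators of BCOV}

Suppose that the $\tau_i=\partial_i\tau$ form a basis of $H^2(X)$. Put $K_i=\partial_i\log I_0$, $\partial_i\tau_j=\Gamma_{ij}^m\tau_m$ and $C_{ijl}=\eta(\tau_i*\tau_j,\tau_l)$. Then
\[
-\nabla_i\one=\tau_i-zK_i\one,\qquad
\nabla_i\nabla_j\one=\tau_i*\tau_j-z(\Gamma^m_{ij}\tau_m+K_i\tau_j+K_j\tau_i)+z^2\frac{\partial_i\partial_jI_0}{I_0}\one .
\]
For an adapted splitting, $P(\tau_i*\tau_j)-\nabla_i\nabla_j\one$ is a $\K$-linear combination of the $z\nabla_m\one$ and $z^2\one$. Let the index $0$ stand for $y$. We obtain
\[
C_{ijl}\Delta^{lm}=\Gamma_{ij}^m+\delta_i^mK_j+\delta_j^mK_i+b_{ij}^m,\qquad
C_{ijl}\Delta^{l0}=-\frac{\partial_i\partial_jI_0}{I_0}-b_{ij}^mK_m-h_{ij},
\]
with rational functions $b_{ij}^m$ and $h_{ij}$. These are the propagator relations of \cite{BCOV}, and $b,h$ are the choice of gauge. For the quintic they are the formulae for $E_{\varphi\varphi}$ and $E_{\varphi\psi}$ in \cite{CGL2}.

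\section{Structures of the equivariant theory}\label{sec:str}

\subsection{The contribution of $X$}

On $H^*(X)[[z]]$ and on $\M_{g,n}$ we have a genuine grading. We write $\approx$ for equality up to terms of larger degree.

By \eqref{eq:hom}, $\bt$ has degree $1$ modulo $N$. So we can \emph{define} $I_0$ and $I_1$ by
\begin{equation}\label{eq:t}
\pi_X\bt(z)\approx I_1+(1-I_0)z\one,\qquad I_1\in H^2(X)[[q]].
\end{equation}
Let $\kappa\ne0$ be the value of $e_T(W)$. Since $\prod_\alpha(b+\zeta^\alpha)=1+b^N$, the normal bundle of $X$ has Euler class $\kappa$. Thus the pairing of $\sH$ on $I_0a$ and $I_0b$ is $\kappa^{-1}\eta(a,b)$, for $a,b\in H^*(X)$.

\begin{lemma}\label{lem:X}
On $H^*(X)$ we have $S_\bt\approx S_\tau$ and
\[
\Omega^\bt_{g,n}(I_0\gamma_1,\dots,I_0\gamma_n)\approx\kappa^{g-1}\Omega_{g,n}(\gamma_1,\dots,\gamma_n)\qquad(n\ge1).
\]
Moreover $\pi_XR(0)^{-1}\one_Y=I_0\one$.
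\end{lemma}

\begin{proof}
The complexes $R\pi_*f^*B$ have the same rank for all $N$ copies of $B$, and $\prod\zeta^\alpha=1$. So the twisting class is $\kappa^{g-1}$ plus classes of positive degree. In lowest degree we therefore have the ordinary theory of $X$ with the insertions \eqref{eq:t}. By the dilaton equation, the insertions $(1-I_0)\psi$ give the factor $I_0^{2-2g-n}$ and replace $I_1$ by $I_1/I_0$. The divisor equation now gives the first two claims.

We have $[S^{-1}\one_Y]_+=\one_Y-(\bt(z)-\bt(0))/z$, whose $X$-component is $\approx I_0\one$. By \eqref{eq:Rinv}, $\pi_XR(0)^{-1}\one_Y\approx I_0\one$. The left side has degree $0$ modulo $N$, so equality holds.
\end{proof}

\subsection{The projector}

Since $S_\bt$ commutes with $\pi_X$, we may define
\[
\Pi(z)=\sum_{k\ge0}\Pi_kz^k:=R\pi_XR^{-1}=S\pi_XS^{-1}.
\]
By \eqref{eq:qde},
\begin{equation}\label{eq:Pi}
\Pi^2=\Pi,\qquad\Pi^*(-z)=\Pi(z),\qquad z\partial_i\Pi=[A_i,\Pi].
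\end{equation}
Let $m=\dim H^*(X)$. Let $U\subset\C^r$ be the set on which the joint generalized kernel of the commuting operators $A_i$ has dimension at most $m$. It is Zariski open.

\begin{lemma}\label{lem:Pi}
The set $U$ contains $0$, and every $\Pi_k$ is regular on $U$. There is a polynomial $\delta$ with $\delta(0)\ne0$ for which $\Pi_k$ has size $O(k+1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Pi}, the $A_i$ commute with $\Pi_0$. The image of $\Pi_0$ has only the degrees $0,1,\frac32,2,3$ modulo $N$, and $A_i$ has degree one. So the $A_i$ are nilpotent on this image. On the kernel of $\Pi_0$, the operator $\theta*$ is invertible, since it is so at $q=0$ by Lemma~\ref{lem:Y}(3). In particular $0\in U$.

Fix $q_0\in U$, and let $a=\sum a_iA_i$ with general constants $a_i$. The characteristic polynomial of $a$ has the form $\lambda^mc(\lambda,q)$. The polynomial $c(0,q)$ vanishes neither at $0$ nor at $q_0$. The projector $\Pi_0$ onto the generalized kernel of $a$ thus has entries in $\C[q,c(0,q)^{-1}]$.

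Over this ring, $a$ is nilpotent on one block and invertible on the other. Hence $[a,\,\cdot\,]$ is invertible on the off-diagonal blocks. For $k\ge1$, \eqref{eq:Pi} gives
\[
[a,\Pi_k]=\sum_ia_i\partial_i\Pi_{k-1},\qquad
\Pi_k-\Pi_0\Pi_k-\Pi_k\Pi_0=\sum_{0<j<k}\Pi_j\Pi_{k-j}.
\]
The first equation determines the off-diagonal blocks of $\Pi_k$, and the second the diagonal ones. By induction, $\Pi_k$ has entries in $\C[q,c(0,q)^{-1}]$. It is therefore regular at $q_0$.

Take $\delta=c(0,q)$ for one choice of $a$. Solving the two equations raises the size by a bounded amount. For a large constant $c_1$, induction then bounds the size of $\Pi_k$ by $(2k-1)c_1$ for all $k\ge1$.
\end{proof}

\subsection{Factorization of the $R$-matrix}

\begin{lemma}\label{lem:fact}
There is a factorization
\[
R(z)=M(z)\,R(0)\,\big(R_X(z)\oplus R'(z)\big).
\]
Here $M$, $R_X$ and $R'$ are symplectic, have the form $1+O(z)$, and have degree $0$ modulo $N$. The coefficient of $z^k$ in $M$ is regular on $U$ and has size $O(k)$.
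\end{lemma}

\begin{proof}
We use the classical intertwiner of two projections \cite[Section~I.4.6]{Ka}:
\[
M=\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}.
\]
The series $(\Pi-\Pi_0)^2=O(z^2)$ commutes with $\Pi$ and $\Pi_0$. The first factor $M_1$ satisfies $M_1\Pi_0=\Pi M_1$ and $M_1^*(-z)M_1(z)=1-(\Pi-\Pi_0)^2$. So $M$ is symplectic and $\Pi=M\Pi_0M^{-1}$. Consequently $R(0)^{-1}M^{-1}R$ commutes with $\pi_X$. The last assertion follows from Lemma~\ref{lem:Pi}.
\end{proof}

\section{Proof of the key propositions}\label{sec:key}

\subsection{Proof of Proposition~\ref{prop:rat}}

Let $\cH$ be the image of $\Pi_0$. It is a graded subbundle of $\sH\otimes\mathcal O_U$. We identify its completion with $H^*(X)[[q]]$ by $I_0^{-1}R(0)^{-1}$. By Lemma~\ref{lem:X}, the section $\Pi_0\one_Y$ corresponds to $\one$. The pairing of $\sH$ corresponds to $\kappa^{-1}\eta$. It is nondegenerate on $\cH$ because $\Pi_0$ is self-adjoint. This proves (a).

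The homogeneous parts of $R_X^{-1}$ have degree at least $-3$ and divisible by $N$. So their degrees are nonnegative. Let $P$ be the part of degree zero. It is a splitting.

By \eqref{eq:Pi}, the operator $M^{-1}(z\partial_i-A_i)M$ commutes with $\Pi_0$. So it preserves $\cH[[z]]$, and so does each of its homogeneous parts. By \eqref{eq:qde}, our identification turns this operator into
\[
R_X\,I_0^{-1}S_\bt\,(z\partial_i-H_i)\,S_\bt^{-1}I_0\,R_X^{-1}.
\]
By Lemma~\ref{lem:X} and the quantum differential equation of $X$, its part of degree one is $P^{-1}\nabla_iP$. This proves (b).

Proposition~\ref{prop:loc} and Lemma~\ref{lem:fact} give
\[
M^{-1}.\Omega^Y=R(0).\big((R_X\oplus R').\Omega^\bt\big).
\]
Insert $n\ge1$ homogeneous sections $\gamma_j$ of $\cH$. On the right, no edge joins $X$ to another fixed component. As the graphs are connected, all their vertices lie over $X$. Lemma~\ref{lem:X} now gives
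\[
(M^{-1}.\Omega^Y)_{g,n}(\gamma_1,\dots,\gamma_n)\approx\kappa^{g-1}(P^{-1}.\Omega)_{g,n}(\gamma_1,\dots,\gamma_n).
\]
The right side has pure degree $3g-3+\sum\deg\gamma_j$. Hence each nonzero correlator of $P^{-1}.\Omega$ is $\kappa^{1-g}$ times the same correlator of $M^{-1}.\Omega^Y$. The latter is regular by Lemmas~\ref{lem:poly} and~\ref{lem:fact}.

Finally, a stable graph of genus $g$ with one leg has $\sum_v(g_v+n_v)=O(g)$. The orders in $z$ of the coefficients of $M$ in a nonzero term also add up to $O(g)$. The same two lemmas bound the size of each term by $O(g)$. This proves (c).\qed

\subsection{Proof of Proposition~\ref{prop:toric}}

We use the genus zero mirror theorem in the following form. Consider a complete intersection of nef line bundles, pulled back from the coarse space, in a semi-projective toric stack. Its equivariant hypergeometric series lies on the twisted Lagrangian cone \cite{CCIT}. Moreover, the twisted $J$-function restricts to the $J$-function of the complete intersection \cite[Section~2]{Ir}.

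For $Y\subset V_N\times W$ the series is
\[
I^Y=z\sum_\beta q^\beta\,\frac{\prod_j[L_j]_{L_j\cdot\beta}}{\prod_\rho\Big([D_\rho]_{D_\rho\cdot\beta}\prod_\alpha[D_\rho+t_\alpha]_{D_\rho\cdot\beta}^{\,b_\rho}\Big)}\,\one_\beta .
\]
Here $\beta$ runs over effective orbifold degrees, and $\one_\beta$ is the unit of the corresponding sector. The coefficient of $q^\beta$ has degree $1-N\theta\cdot\beta$. Thus $I^Y=z+O(z^{-1})$ at $z=\infty$, and so $J=I^Y$.

Only the terms with $\beta\in\mathbb L$ have a component on $X$. Since
\[
\prod_\alpha(D_\rho+az+\zeta^\alpha)=1+(D_\rho+az)^N,
\]
we have $\pi_XJ\approx I$ near $z=0$. Hence \eqref{eq:t} and \eqref{eq:I} define the same $I_0$ and $I_1$.

For each $\beta\in\mathbb L$, comparing the coefficients of $q^d$ and $q^{d-\beta}$ gives the usual hypergeometric operator annihilating $I^Y$. By \eqref{eq:qde}, its symbol is a relation among the $A_i$. So every joint eigenvalue $p\in\mathbb L\otimes\C$ satisfies \eqref{eq:disc} with $D_\rho(p)$ replaced by
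\[
D_\rho(p)\big(1+D_\rho(p)^N\big)^{b_\rho}.
\]

Suppose that $q_0\in(\C^*)^r$ is not in $U$. Then the eigenvalue $0$ has larger multiplicity at $q_0$ than at a general point. So there are points $q_n\to q_0$ and nonzero joint eigenvalues $p_n\to0$. The two sides of \eqref{eq:disc} have the same degree in $p$, because $\sum D_\rho=\sum L_j$. Hence any limit point of $p_n/|p_n|$ solves \eqref{eq:disc} at $q_0$. Thus $q_0$ lies on the discriminant.\qed

\subsection{Proof of Proposition~\ref{prop:feyn}}\label{sec:feyn}

Consider the CohFTs on $H^*(X)$ with unit $\one$ and pairing $\eta$ whose value on $\gamma_1,\dots,\gamma_n$ has degree $3g-3+\sum\deg\gamma_j$. Splittings preserve this class. For such a theory, let $\dl\cdots\dr$ be the sum of the stable correlators, weighted by $\hbar^{g-1}/n!$, with $n$ further insertions $x+y\psi\one$. Put
\[
\Phi=\dl\ \dr,\qquad\Psi=(1-y)e^\Phi .
\]
For $\Omega$, the dilaton equation shows that $\Psi$ is \eqref{eq:Psi}. We must show that $P^{-1}$ sends $\Psi$ to $(e^{\hbar\Delta/2}\Psi)(x,y+\ell(x))$.

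View $\ell$ as a map $H^2\to H^0$, with adjoint $\ell^*\colon H^6\to H^4$. Then $P''=1+z(\ell+\ell^*)$ is a splitting with zero propagator. Write $P=P'P''$. The splitting $P'$ has propagator $\Delta$ and zero linear form. The operator $P'-1$ has image in $(H^0\oplus H^2)[z]$ and kills this space. So both factors have the form $1+\varrho$, where $\varrho^2=0$ and $\varrho$ is infinitesimally symplectic. Their propagators are linear in $\varrho$.

It therefore suffices to prove that, along the group $1+\epsilon\varrho$,
\begin{equation}\label{eq:flow}
\partial_\epsilon\Psi=\Big(\frac\hbar2\Delta+\ell(x)\partial_y\Big)\Psi,
\end{equation}
where $\Delta$ and $\ell$ now belong to $1+\varrho$.

The edge term has degree two, so it has the form
\[
-\frac{(\varrho(z)\otimes1+1\otimes\varrho(w))\eta^{-1}}{z+w}=\Delta+\one\otimes u(w)+u(z)\otimes\one,\qquad\deg u=2 .
\]
Let $e_0=z\one$, and let $e_1,\dots,e_h$ be a basis of $H^2$. Multiply by $z+w$ and compare the terms whose first factor is $z\one$. This gives
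\begin{equation}\label{eq:u}
u(z)=-z\,\Delta^{0b}e_b-\ell^\vee,\qquad\text{where }\eta(\ell^\vee,x)=\ell(x).
\end{equation}
In particular $\Delta$ and $\ell$ determine $\varrho$ linearly. Hence they determine $P$ polynomially, as used in the proof of Corollary~\ref{cor}.

The legs and the graphs with one edge give
\[
\partial_\epsilon\Phi=\ell(x)\partial_y\Phi+\frac\hbar2\Delta^{ab}(\Phi_{ab}+\Phi_a\Phi_b)+\hbar\dl\one,u\dr+\hbar\dl\one\dr\dl u\dr .
\]
We have $\dl\one\dr=0$ for degree reasons. The string equation, together with the three-point term in genus zero, gives
\[
\dl\one,u\dr=\dl[u/z]_+\dr+y\dl\one,u\dr+\hbar^{-1}\eta(u(0),x).
\]
By \eqref{eq:u},
\[
\hbar\dl\one,u\dr=-\frac{\hbar\Delta^{0b}\Phi_b+\ell(x)}{1-y}.
\]
These are exactly the terms that arise when the operator in \eqref{eq:flow} differentiates the factor $1-y$ of $\Psi$. This proves \eqref{eq:flow}.\qed

\end{document}
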